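\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ba}{\mathfrak{a}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
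\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Boutot's theorem in positive characteristic via traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a reductive group $G$ act on an affine variety $\Spec A$ over an algebraically closed field of any characteristic. Suppose that $\Spec A$ is smooth, or has an equivariant rational resolution, and that $H^i(G,A)=0$ for $i>0$. We prove that every higher cohomology class of the structure sheaf on a modification of $\Spec A^G$ is killed by a further modification. We assume neither that $A^G\subseteq A$ is pure nor that $\Spec A^G$ has a resolution. As an application, every resolution of the quotient of a polynomial ring with a good filtration is rational and satisfies Grauert--Riemenschneider vanishing.
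\end{abstract}

\maketitle

\section{Introduction}

Over a field of characteristic zero, the ring of invariants of a reductive group is a pure subring, and many properties of singularities pass to pure subrings. Hochster and Roberts \cite{HR} proved that the invariants of a regular ring are Cohen--Macaulay. Boutot \cite{Bou} proved that rational singularities descend along pure extensions. Schoutens \cite{Sch} used ultraproducts to do the same for $\mathbb{Q}$-Gorenstein log terminal singularities. Yamaguchi \cite{Yam} extended that method to multiplier ideals, and Zhuang \cite{Zhu} proved descent for singularities of klt type.

Two ingredients of this theory are lost in characteristic $p>0$. The first is purity. Hochster, Jeffries, Pandey and Singh \cite{HJPS} showed that the classical rings of invariants are usually not pure in their polynomial rings. As pointed out in \cite{Yam}, this is what prevents a direct reduction modulo $p$. Hashimoto \cite{Has} found a substitute: if a polynomial ring has a good filtration, then its ring of invariants is strongly $F$-regular.

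The second is Grauert--Riemenschneider vanishing, on which Boutot's proof rests. Strongly $F$-regular rings are pseudo-rational by Smith \cite{Smi}, but this says nothing about most of the sheaves $R^i\pi_*\sO_Y$ on a resolution $\pi\colon Y\to X$. Their vanishing is difficult even for smooth $X$, where it is a theorem of Chatzistamatiou and R\"ulling \cite{CR1,CR2}, who also treated tame finite quotients. For strongly $F$-regular threefolds it is due to Baudin, Kawakami and R\"osler \cite{BKR}. Spreading out a complex resolution gives the vanishing for all large $p$, but gives no information at a given prime.

We prove Boutot's theorem for reductive quotients in every characteristic, with purity replaced by the vanishing of group cohomology. Since resolutions are not known to exist, we use a notion that does not refer to them. Call a normal affine variety $X$ \emph{birationally acyclic} if, for every modification $Y\to X$ and every $i>0$, each class in $H^i(Y,\sO_Y)$ pulls back to zero on some modification of $Y$.

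\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $G$ be a reductive group over an algebraically closed field, acting on an affine variety $\Spec A$. Assume that
\begin{enumerate}[\rm(i)]
\item $\Spec A$ is smooth or, more generally, has a $G$-equivariant projective resolution $W$ with $R\Gamma(W,\sO_W)=A$;
\item $H^i(G,A)=0$ for all $i>0$.
\end{enumerate}
Then $X=\Spec A^G$ is birationally acyclic. In particular, $R\pi_*\sO_Y=\sO_X$ for every resolution $\pi\colon Y\to X$.
\end{thm}

Condition (ii) holds if $G$ is linearly reductive, and also if $A$ has a good filtration. For trivial $G$ and smooth $X$, the theorem extends that of Chatzistamatiou and R\"ulling to modifications with arbitrary singularities.

The proof has two steps. Let $W'$ be a modification of a smooth variety $W$, and let $\eta\in H^i(W',\sO_{W'})$. We compute the trace of $\eta$ on the derived fibre product of $W'$ with a further modification $B$. By base change this trace comes from $W$. It is also the sum of $\eta$ and of traces on sheaves which vanish generically on $B$. The main point is that the latter traces are killed by blowing up flattening strata, and these blow-ups are equivariant. In the second step we descend to $X$. A finiteness theorem of Touz\'e and van der Kallen makes the derived invariants a perfect complex of rank one, and the trace on that complex replaces the Reynolds operator.

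The use of traces to split a pullback map is taken from Bhatt's proof \cite{Bha} of Kov\'acs's criterion for rational singularities \cite{Kov}. The idea of comparing a fibre product with the diagonal is that of \cite{CR1}, where it is carried out with algebraic cycles on smooth varieties.

Combining Theorem \ref{intro1} with Hashimoto's theorem gives the following.

\begin{thm}[Corollary \ref{GR}]
Let $V$ be a finite-dimensional representation of a connected reductive group $G$ such that $\Sym V$ has a good filtration, and let $X=\Spec(\Sym V)^G$. For every resolution $\pi\colon Y\to X$,
\begin{equation}
R\pi_*\sO_Y=\sO_X\qquad\text{and}\qquad R\pi_*\omega_Y=\omega_X .
\end{equation}
\end{thm}

This applies in every characteristic to invariants of tuples of matrices, and to invariants and semi-invariants of arbitrary quivers. We do not prove the corresponding statement for all strongly $F$-regular rings, or for all pure subrings of regular rings; see Question \ref{question}.

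Throughout, $k$ is an algebraically closed field, and a variety is an integral separated $k$-scheme of finite type. A \emph{modification} is a projective birational morphism of varieties. A \emph{resolution} is a proper birational morphism from a smooth variety. Algebraic groups are smooth and affine, and need not be connected.

\section{Traces of perfect complexes}

This section recalls traces and attaches a cohomology class to a family of complexes.

Let $Q$ be a perfect complex on a variety $B$. Evaluation defines a morphism
\begin{equation}\label{trace}
R\sH om(Q,Q)\cong Q\otimes^L Q^\vee\longrightarrow\sO_B,
\end{equation}
and hence maps $\tr\colon\Ext^i(Q,Q)\to H^i(B,\sO_B)$.

\begin{prop}[{\cite[V.3.7]{Ill}}]\label{Illusie}
The trace has the following properties.
\begin{enumerate}[\rm(i)]
\item It commutes with derived pullback.
\item $\tr(\theta\cdot\mathrm{id}_Q)=\rk(Q)\,\theta$ for $\theta\in H^i(B,\sO_B)$.
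\item Suppose that $Q$ has a finite filtration with perfect graded pieces, and that $u\colon Q\to Q[i]$ is a morphism in the filtered derived category. Then $\tr(u)$ is the sum of the traces of $u$ on the graded pieces.
\end{enumerate}
\end{prop}

Let $\pi\colon W'\to W$ be a proper birational morphism of varieties with $W$ smooth. Then $R\pi_*\sO_{W'}$ is perfect of rank one. A class $\eta\in H^i(W',\sO_{W'})$ acts on it by multiplication, and we write $\Tr(\eta)\in H^i(W,\sO_W)$ for the trace of this action. Proposition \ref{Illusie}(ii) gives the following.

\begin{lem}[cf.\ \cite{Bha}]\label{inj}
We have $\Tr(\pi^*\theta)=\theta$ for all $\theta\in H^i(W,\sO_W)$. In particular $\pi^*$ is injective.
\end{lem}

\begin{notation}\label{not}
Fix a variety $Y$, an immersion $Y\hookrightarrow\PP=\PP^N_k$, and a class $\eta\in H^i(Y,\sO_Y)$. For a variety $B$, let $q\colon Y\times B\to B$ be the projection. Let $\sP(B)$ be the category of bounded complexes with coherent cohomology on $Y\times B$ which have finite Tor-dimension over $B$ and whose support is proper over $B$. For $b\colon B'\to B$, we also write $b^*$ for pullback along $\mathrm{id}_Y\times b$.
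\end{notation}

If $\sF\in\sP(B)$, then $Rq_*\sF$ has bounded coherent cohomology. It has finite Tor-dimension by the projection formula, so it is perfect.

\begin{defn}
For $\sF\in\sP(B)$, let $\tau_B(\sF)\in H^i(B,\sO_B)$ be the trace of the morphism $Rq_*\sF\to Rq_*\sF[i]$ induced by multiplication with $\eta$.
\end{defn}

\begin{lem}\label{tau}
\begin{enumerate}[\rm(i)]
\item For $b\colon B'\to B$ and $\sF\in\sP(B)$, we have $Lb^*\sF\in\sP(B')$ and $\tau_{B'}(Lb^*\sF)=b^*\tau_B(\sF)$.
\item $\tau_B$ is additive on finite filtrations whose graded pieces lie in $\sP(B)$.
\item If $\Gamma_h\subseteq Y\times B$ is the graph of a morphism $h\colon B\to Y$, then $\tau_B(\sO_{\Gamma_h})=h^*\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $q$ is flat, $Lb^*$ preserves finite Tor-dimension over the base, and the base change morphism $Lb^*Rq_*\to Rq_*Lb^*$ is an isomorphism of functors. So (i) follows from Proposition \ref{Illusie}(i). Tensoring a filtered complex with $\eta\colon\sO\to\sO[i]$ gives a morphism in the filtered derived category, and $Rq_*$ extends to that category. So (ii) follows from Proposition \ref{Illusie}(iii). In (iii), we have $Rq_*\sO_{\Gamma_h}=\sO_B$, and $\eta$ acts as $h^*\eta$.
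\end{proof}

\section{Cohomology of reductive groups}

Here we list the facts about group cohomology that we need. A general reference is \cite{Jan}.

Let an algebraic group $G$ act on a variety $Z$, and let $\mathcal M$ be an equivariant quasi-coherent sheaf. We write $H^n_G(Z,\mathcal M)$ for its cohomology on the stack $[Z/G]$. There is a functorial spectral sequence
\begin{equation}\label{ss}
E_2^{a,c}=H^a(G,H^c(Z,\mathcal M))\Longrightarrow H^{a+c}_G(Z,\mathcal M).
\end{equation}

\begin{thm}[Touz\'e--van der Kallen {\cite{TvdK}}]
Let a reductive group $G$ act rationally on a finitely generated commutative $k$-algebra $A$. Then $H^*(G,A)$ is a finitely generated $k$-algebra.
\end{thm}

\begin{cor}\label{CFG}
Suppose moreover that $H^i(G,A)=0$ for $i>0$. If $M$ is a finitely generated $A$-module with a compatible $G$-action, then $\bigoplus_iH^i(G,M)$ is a finitely generated $A^G$-module.
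\end{cor}

\begin{proof}
Apply the theorem to the square-zero extension $A\oplus M$. Its cohomology ring is the square-zero extension of $A^G$ by $H^*(G,M)$.
\end{proof}

Let $G$ be connected and reductive. A $G$-module has a \emph{good filtration} if it has an exhaustive increasing filtration whose quotients are dual Weyl modules. Such a module has no higher cohomology, and tensor products of such modules again have good filtrations \cite[II.4]{Jan}.

\begin{thm}[Hashimoto {\cite{Has}}]\label{Hashimoto}
Suppose that $\operatorname{char}k>0$, and let $V$ be a finite-dimensional representation of a connected reductive group $G$. If $\Sym V$ has a good filtration, then $(\Sym V)^G$ is strongly $F$-regular. In particular it is Cohen--Macaulay.
\end{thm}

\section{Thin sheaves and flattening strata}

We keep Notation \ref{not}. We show that a sheaf which vanishes generically on $B$ has trace zero after a sequence of blow-ups that does not depend on $\eta$.

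A coherent sheaf on $Y\times B$ whose support is proper over $B$ has a coherent direct image on $\PP\times B$. Twists and Hilbert polynomials refer to this direct image. Polynomials are ordered by their values at large integers.

\begin{defn}
A coherent sheaf $\sF$ on $Y\times B$ is \emph{thin} if its support is proper over $B$, its Tor-dimension over $B$ is at most one, and it vanishes over a dense open subset of $B$. A thin sheaf is \emph{elementary} if, for some effective Cartier divisor $D\subset B$, it is a sheaf on $Y\times D$ which is flat over $D$.
\end{defn}

\begin{lem}\label{pull}
Let $b\colon B'\to B$ be a modification. If $\sF$ is thin, then $Lb^*\sF=b^*\sF$, and this sheaf is thin. Hence $b^*$ preserves short exact sequences of thin sheaves. It also preserves elementary sheaves.
\end{lem}

\begin{proof}
Locally, $\sF$ is the cokernel of an injection $\sE_1\to\sE_0$ of $B$-flat sheaves. The map $b^*\sE_1\to b^*\sE_0$ is injective over the generic point of $B'$. Its source is $B'$-flat, so it is injective. For the last assertion, note that $b^{-1}(D)$ is an effective Cartier divisor.
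\end{proof}

\begin{lem}\label{elementary}
If $\sF$ is elementary, then $\tau_B(\sF)=0$.
\end{lem}

\begin{proof}
The Koszul complex of the coordinates of $\PP$ gives locally split exact sequences
\begin{equation}
0\to\sF(m)\to\sF(m+1)^{\oplus (N+1)}\to\cdots\to\sF(m+N+1)\to0.
\end{equation}
By additivity and descending induction, it suffices to show that $\tau_B(\sF(m))=0$ for $m\gg0$.

Let $j\colon D\to B$ be the inclusion. Since $\sF$ is flat over $D$, for $m\gg0$ the derived direct image of $\sF(m)$ on $D$ is a locally free sheaf $Q$. The class $\eta$ acts on it by an element
\begin{equation}
\varphi\in\Ext^i_D(Q,Q)=H^i(B,j_*\mathcal End_D(Q)),
\end{equation}
and $\tau_B(\sF(m))=\tr(j_*\varphi)$. This is the image of $\varphi$ under the map induced on $H^i$ by the composite
\begin{equation}
j_*\mathcal End_D(Q)\longrightarrow R\sH om_B(j_*Q,j_*Q)\longrightarrow\sO_B,
\end{equation}
where the second arrow is \eqref{trace}. The composite is a morphism from a torsion sheaf to $\sO_B$, so it is zero.
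\end{proof}

\begin{lem}[cf.\ \cite{AP}]\label{wo}
Fix integers $c$ and $r\ge1$. There is no infinite strictly decreasing sequence of Hilbert polynomials of quotients of $\sO_\PP(-c)^{\oplus r}$.
\end{lem}

\begin{proof}
By passing to initial submodules, we may assume that each quotient is defined by an $r$-tuple of monomial ideals. Antichains of monomial ideals are finite \cite{Mac}, and ascending chains stabilize. Hence every infinite sequence of monomial ideals has an infinite subsequence which is weakly decreasing under inclusion. Applying this $r$ times gives an infinite subsequence of the quotients whose Hilbert polynomials are weakly increasing.
\end{proof}

We use the flattening stratification \cite[Lecture 8]{Mum}, \cite{Nit} in the following form. Let $\sF$ be a coherent sheaf on $\PP\times B$. Its fibres have finitely many Hilbert polynomials; let $P_\sF$ be the largest. There is a closed subscheme $S_\sF\subseteq B$ such that a morphism $T\to B$ factors through $S_\sF$ if and only if $\sF_T$ is $T$-flat with Hilbert polynomial $P_\sF$.

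\begin{prop}\label{devissage}
Let $\sF$ be a thin sheaf which vanishes over a dense open subset $U\subseteq B$. There is a composition $b\colon B'\to B$ of blow-ups, with centres lying over $B\setminus U$, such that $b^*\sF$ has a finite filtration with elementary quotients. Consequently $b^*\tau_B(\sF)=0$ for every $i$ and every $\eta$.

Suppose moreover that an algebraic group $G$ acts linearly on $\PP$, preserves $Y$, and acts on $B$, and that $\sF$ is equivariant. Then all the centres are $G$-stable.
\end{prop}

\begin{proof}
We may assume that $\sF\ne0$. Put $P=P_\sF$. Since $P\neq0$, the subscheme $S_\sF$ does not meet $U$. Let $b_1\colon B_1\to B$ be its blow-up, and put $\sF'=b_1^*\sF$ and $D=b_1^{-1}(S_\sF)$. Then $D$ is an effective Cartier divisor, $P_{\sF'}=P$ and $S_{\sF'}=D$. Consider the exact sequence
\begin{equation}\label{peel}
0\to\sF_1\to\sF'\to\sF'|_{Y\times D}\to0,\qquad \sF_1=\sO_{B_1}(-D)\cdot\sF'.
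\end{equation}
The right-hand term is flat over $D$, so it is elementary. The middle term is thin by Lemma \ref{pull}. The long exact sequence of Tor shows that $\sF_1$ is thin.

We claim that $P_{\sF_1}<P$. Let $x\in B_1$ be a closed point. If $x\notin D$, then $\sF_1=\sF'$ near the fibre over $x$, and this fibre has Hilbert polynomial smaller than $P$. Suppose that $x\in D$. Let $(O,\n)$ be the local ring of $B_1$ at $x$, and let $a\in\n$ be an equation of $D$. Over $O$ we have $\sF_1=a\sF'$. This is a quotient of $\sF'$, so its fibre at $x$ has Hilbert polynomial $P_1\le P$.

Put $M_m=H^0(\PP_O,\sF'(m))$, and let $\Phi_m$ be a minimal presentation matrix of this $O$-module. By Serre vanishing, the following hold for $m\gg0$:
\begin{itemize}
\item $M_m$ is minimally generated by $P(m)$ elements;
\item $H^0(\PP_O,\sF_1(m))=aM_m$, and it is minimally generated by $P_1(m)$ elements.
\end{itemize}
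Furthermore, for a fixed ideal $J\subseteq\n$, the sheaf $\sF'/J\sF'$ is flat over $O/J$ if and only if $M_m/JM_m$ is free over $O/J$ for $m\gg0$. This means that $J$ contains the entries of $\Phi_m$ for $m\gg0$.

Taking $J=(a)$, we can write $\Phi_m=a\Psi_m$ for $m\gg0$. If the entries of $\Psi_m$ were in $\n$ for all $m\gg0$, then $\sF'/a\n\sF'$ would be flat over $O/a\n$. The universal property of $D$ would give $a\in a\n$, which is impossible because $a\ne0$. So $\Psi_m$ has a unit entry for infinitely many $m$. Since $O$ is a domain, $aM_m\cong\Coker\Psi_m$. Thus $P_1(m)<P(m)$ for infinitely many $m$, and the claim follows.

Now repeat the construction with $\sF_1$ on $B_1$, and so on. There are $c$ and $r$ such that every closed fibre of $\sF$ is a quotient of $\sO_\PP(-c)^{\oplus r}$. Every closed fibre of $\sF_n$ is a quotient of a closed fibre of $\sF$. By Lemma \ref{wo}, we reach $\sF_n=0$ after finitely many steps. By Lemma \ref{pull}, the sequences \eqref{peel} pull back to the required filtration on $B'=B_n$. The vanishing of the trace follows from Lemmas \ref{tau} and \ref{elementary}.

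In the equivariant case, $S_\sF$ is $G$-stable by its universal property. Hence $G$ acts on $B_1$ and $\sF_1$ is equivariant. The same holds at every later step.
\end{proof}

\section{Modifications of smooth varieties}

In this section, $G$ is any algebraic group, and $W$ is a smooth $G$-variety with a $G$-linearized ample line bundle.

\begin{defn}
A \emph{$G$-modification} is an equivariant modification whose source has a $G$-linearized ample line bundle.
\end{defn}

If a variety has a linearized ample line bundle, then its blow-up along a nonzero $G$-stable ideal is a $G$-modification.

\begin{thm}\label{smooth}
Let $\pi\colon W'\to W$ be a $G$-modification which is an isomorphism over a $G$-stable dense open subset $U\subseteq W$. There is a $G$-modification $b\colon W''\to W'$, which is an isomorphism over $U$, such that
\begin{equation}
b^*\eta=b^*\pi^*\Tr(\eta)
\end{equation}
for every $i$ and every $\eta\in H^i(W',\sO_{W'})$.
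\end{thm}

\begin{proof}
We use Notation \ref{not} with $Y=W'$, immersed equivariantly in a projective space $\PP$ on which $G$ acts linearly. Let $\Gamma\subseteq W'\times W$ be the graph of $\pi$. Since $W$ is smooth and $\pi$ is proper, $\sO_\Gamma\in\sP(W)$. By definition,
\begin{equation}\label{graph}
\tau_W(\sO_\Gamma)=\Tr(\eta).
\end{equation}

The graph $\Gamma$ is closed in the smooth variety $\PP\times W$. Choose a finite resolution $\sE^\bullet\to\sO_\Gamma$ by equivariant locally free sheaves on $\PP\times W$, and let $\sI^j$ be the image of $\sE^{j-1}\to\sE^j$. Since $\sO_\Gamma$ is flat over $U$, so is every $\sI^j$. Thus the quotients $\sE^{j-1}\to\sI^j$ define sections over $U$ of Quot schemes which are projective over $W$.

Let $B$ be the closure of $U$ in the fibre product over $W$ of $W'$ and these Quot schemes. The Quot schemes carry actions of $G$ with linearized relatively ample determinant bundles. So the projection $h\colon B\to W'$ is a $G$-modification, and it is an isomorphism over $U$. Put
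\begin{equation}
\sK=L(\pi h)^*\sO_\Gamma\in\sP(B).
\end{equation}

Viewed on $\PP\times B$, the cohomology sheaves $\sH^j(\sK)$ are those of the pulled-back complex $\sE_B^\bullet$. The image of $\sE_B^{j-1}\to\sE_B^j$ and the universal quotient of $\sE_B^{j-1}$ are two quotients without $\sO_B$-torsion which agree over $U$. They are therefore equal. So the images of the differentials of $\sE_B^\bullet$ are $B$-flat, and hence so are the kernels. It follows that each $\sH^j(\sK)$ has Tor-dimension at most one over $B$.

For $j<0$, the sheaf $\sF_j=\sH^j(\sK)$ vanishes over $U$, so it is thin. The sheaf $\sH^0(\sK)=\sO_{W'\times_WB}$ surjects onto the $B$-flat sheaf $\sO_{\Gamma_h}$. This surjection is an isomorphism over $U$, so its kernel $\sF_0$ is thin as well. By \eqref{graph} and Lemma \ref{tau},
\begin{equation}
h^*\pi^*\Tr(\eta)=\tau_B(\sK)=h^*\eta+\sum_{j\le0}\pm\,\tau_B(\sF_j).
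\end{equation}
The finitely many sheaves $\sF_j$ are equivariant and do not depend on $\eta$. Apply Proposition \ref{devissage} to them one after another, using Lemma \ref{pull}. This gives a $G$-modification $W''\to B$, which is an isomorphism over $U$, on which the last sum vanishes.
\end{proof}

\begin{cor}\label{kill}
Suppose that $H^c(W,\sO_W)=0$ for $c>0$, and that $A=H^0(W,\sO_W)$ satisfies $H^a(G,A)=0$ for $a>0$. Let $\pi$ and $U$ be as in Theorem \ref{smooth}, and let $i>0$. There is a $G$-modification $Z\to W'$, which is an isomorphism over $U$, such that the map
\begin{equation}
H^i_G(W',\sO_{W'})\to H^i_G(Z,\sO_Z)
\end{equation}
is zero.
\end{cor}

\begin{proof}
Since $W$ is normal, every modification of $W$ has ring of functions $A$. So in \eqref{ss} the terms $E_2^{a,0}$ with $a>0$ vanish for every $G$-modification. For $c>0$ the map $\Tr$ takes values in $H^c(W,\sO_W)=0$. Hence the morphism $b$ of Theorem \ref{smooth} induces zero on $H^c(W',\sO_{W'})$, and therefore on $E_2^{a,c}$.

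It follows that $b^*$ induces zero on the graded pieces of $H^i_G$ for the filtration given by \eqref{ss}. This filtration has $i+1$ steps, so it suffices to apply Theorem \ref{smooth} $i+1$ times.
\end{proof}

\section{Reductive quotients}

In this section, $G$ is a reductive group acting on an affine variety $\Spec A$, and $H^i(G,A)=0$ for $i>0$. We put $R=A^G$ and $X=\Spec R$.

\begin{prop}\label{perfect}
Let $B\to X$ be a morphism from a variety with trivial $G$-action. Let $Z$ be a $G$-variety with an equivariant projective morphism to $\Spec A\times_XB$, and suppose that $Z$ is flat over $B$. Let $f\colon[Z/G]\to B$ be the induced morphism. Then $Rf_*\sO$ is a perfect complex on $B$.
\end{prop}

\begin{proof}
We may assume that $B=\Spec C$. For a $C$-module $N$, write
\begin{equation}
T^j(N)=H^j_G(Z,\sO_Z\otimes_CN).
\end{equation}
Since $Z$ is flat over $B$, a short exact sequence of $C$-modules gives a long exact sequence of the $T^j$.

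The stack $[Z/G]$ is quasi-compact with affine diagonal. Choose a smooth cover of it by an affine scheme. The functions on the \v{C}ech nerve of this cover form a complex $K^\bullet$ of flat $C$-modules, in nonnegative degrees, with $T^j(N)=H^j(K^\bullet\otimes_CN)$. In particular $T^j$ commutes with filtered colimits and with localization.

\emph{Step 1. If $N$ is finitely generated, then $\bigoplus_jT^j(N)$ is a finitely generated $C$-module.}
The modules $H^c(Z,\sO_Z\otimes_CN)$ are finitely generated over $A\otimes_kC$, and they vanish for large $c$. The algebra $A\otimes_kC$ has no higher $G$-cohomology, and its invariants are $R\otimes_kC$. By Corollary \ref{CFG} and \eqref{ss}, the module $\bigoplus_jT^j(N)$ is finitely generated over $R\otimes_kC$. Since $Z$ maps to the fibre product over $X$, the ring $R$ acts through $C$.

\emph{Step 2. There is an integer $e\ge0$ such that $T^j(N)=0$ for all $j>e$ and all $N$.}
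Let $\Spec C'$ be a closed subvariety of $B$. By Step 1 there is $e'$ with $T^j(C')=0$ for $j>e'$. At a smooth closed point $x$ of $\Spec C'$, the residue field $k(x)$ has a finite resolution by free $C'_x$-modules. Hence $T^j(k(x))=0$ for $j>e'$. By Noetherian induction, there is $e$ such that $T^j(k(x))=0$ for all $j>e$ and all closed points $x\in B$.

We show that this $e$ works for every finitely generated $N$, by induction on the dimension of the support. Using a prime filtration, we may assume that $N=C'$ is a domain of positive dimension. Let $x$ be a closed point of $\Spec C'$, and choose $0\ne t\in C'$ vanishing at $x$. For $j>e$ we have $T^j(C'/tC')=0$ by induction, so $t$ acts surjectively on $T^j(C')$. By Step 1 and Nakayama's lemma, $T^j(C')_x=0$. Hence $T^j(C')=0$. The case of arbitrary $N$ follows by taking filtered colimits.

\emph{Step 3.}
Let $L=\Coker(K^e\to K^{e+1})$. Since $T^{e+1}=0$, the map $L\otimes_CN\to K^{e+2}\otimes_CN$ is injective for every $N$. So $L$ is a pure submodule of a flat module, and is flat. Put $L'=\Ker(K^e\to K^{e+1})$. The exact sequence
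\begin{equation}
0\to L'\to K^e\to K^{e+1}\to L\to0
\end{equation}
shows that $L'$ is flat. Thus $K^\bullet$ is quasi-isomorphic to the bounded complex of flat modules $K^0\to\cdots\to K^{e-1}\to L'$. Its cohomology is finitely generated by Step 1, so it is perfect.
\end{proof}

\begin{thm}\label{main}
Suppose that there is a $G$-equivariant projective resolution $W\to\Spec A$ with $R\Gamma(W,\sO_W)=A$. Then $X$ is birationally acyclic. Moreover, $R\pi_*\sO_Y=\sO_X$ for every resolution $\pi\colon Y\to X$.
\end{thm}

\begin{proof}
The ring $A=H^0(W,\sO_W)$ is normal, and hence so is $R$. Since $W$ is normal and quasi-projective, it has a $G$-linearized ample line bundle. For connected $G$ this is Sumihiro's theorem \cite{Sum}. In general, take the tensor product of the translates of a $G^\circ$-linearized ample bundle over $G/G^\circ$.

Let $Y\to X$ be a modification, and let $\eta\in H^i(Y,\sO_Y)$ with $i>0$. Write $Y$ as the blow-up of a nonzero ideal $\ba\subseteq R$, and put $X^\circ=X\setminus V(\ba)$. Let $W'\to W$ be the blow-up of $\ba\sO_W$. It is a $G$-modification, it is an isomorphism over the preimage $U$ of $X^\circ$, and it has a $G$-invariant morphism to $Y$.

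By Corollary \ref{kill}, there is a $G$-modification $Z\to W'$, which is an isomorphism over $U$, such that $\eta$ pulls back to zero in $H^i_G(Z,\sO_Z)$. By the flattening theorem of Raynaud and Gruson \cite[I.5.2.2]{RG}, there is a modification $b\colon B\to Y$ such that the strict transform $Z_B\subseteq Z\times_YB$ is flat over $B$. This strict transform is the closure of the generic fibre, so it is a $G$-stable subvariety. It is projective over $\Spec A\times_XB$.

Let $f\colon[Z_B/G]\to B$ be the induced morphism. By Proposition \ref{perfect}, the complex $Q=Rf_*\sO$ is perfect. The generic fibre of $Z_B\to B$ is the generic fibre of $W\to X$. So the generic stalk of $Q$ is
\begin{equation}
R\Gamma(G,R\Gamma(W,\sO_W))\otimes_Rk(X)=k(X),
\end{equation}
and $Q$ has rank one.

Multiplication by $b^*\eta$ on $Q$ is obtained by applying $Rf_*$ to the morphism $f^*b^*\eta\colon\sO\to\sO[i]$. This morphism is zero by the choice of $Z$. By Proposition \ref{Illusie}(ii),
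\begin{equation}
b^*\eta=\tr(b^*\eta\cdot\mathrm{id}_Q)=0.
\end{equation}
So $X$ is birationally acyclic.

Finally, let $\pi\colon Y\to X$ be a resolution. By Chow's lemma, $Y$ is dominated by a modification of $X$. So every class in $H^i(Y,\sO_Y)$ with $i>0$ is killed by a proper birational morphism to $Y$. It is zero by Lemma \ref{inj}. Since $X$ is normal, we also have $\pi_*\sO_Y=\sO_X$.
\end{proof}

The next statement is Kov\'acs's splitting condition. It holds whether or not $X$ has a resolution.

\begin{cor}
Under the hypotheses of Theorem \ref{main}, the morphism $\sO_X\to R\pi_*\sO_Y$ has a left inverse for every modification $\pi\colon Y\to X$.
\end{cor}

\begin{proof}
Let $d=\dim X$. The higher cohomology of a modification is a finitely generated $R$-module. So there is a tower of modifications $Y_d\to\cdots\to Y_0=Y$ in which each map kills all higher cohomology. The complexes $\tau_{\ge1}R\Gamma(Y_j,\sO_{Y_j})$ have cohomology in degrees $1,\dots,d$. A composite of $d$ morphisms between such complexes, each of them zero on cohomology, is zero. Hence $R\Gamma(Y,\sO_Y)\to R\Gamma(Y_d,\sO_{Y_d})$ factors through $H^0(Y_d,\sO_{Y_d})=R$. The resulting map $R\Gamma(Y,\sO_Y)\to R$ is the identity on $H^0$.
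\end{proof}

\begin{cor}\label{GR}
Under the hypotheses of Theorem \ref{main}, suppose that $X$ is Cohen--Macaulay. Then
\begin{equation}
R\pi_*\sO_Y=\sO_X\qquad\text{and}\qquad R\pi_*\omega_Y=\omega_X
\end{equation}
for every resolution $\pi\colon Y\to X$. All these hypotheses hold if $G$ is connected and $A=\Sym V$ has a good filtration, where $V$ is a finite-dimensional representation.
\end{cor}

\begin{proof}
The first equality is Theorem \ref{main}. Its Grothendieck dual is $R\pi_*\omega_Y[\dim X]=\omega_X^\bullet$, which is the second equality when $X$ is Cohen--Macaulay. If $A=\Sym V$ has a good filtration, then it has no higher $G$-cohomology, and we take $W=\Spec A$. The quotient is Cohen--Macaulay by Theorem \ref{Hashimoto} in positive characteristic, and by \cite{HR} in characteristic zero.
\end{proof}

\begin{exa}
\begin{enumerate}[\rm(i)]
\item Let $G$ be a product of groups $\GL(E_s)$ or $\SL(E_s)$. Let $V$ be a direct sum of modules of the forms $E_s$, $E_s^\vee$ and $E_s\otimes E_t^\vee$, where $s=t$ is allowed. Then $\Sym V$ has a good filtration, by the Cauchy filtration and stability under tensor products. So Corollary \ref{GR} applies in every characteristic. This covers tuples of matrices under simultaneous conjugation, and the invariants and semi-invariants of every quiver. It includes the non-pure extension from \cite{HJPS} that is mentioned in \cite{Yam}.
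\item For a connected reductive group $G$, the algebra $k[G]$ has a good filtration under conjugation \cite[II.4]{Jan}. Hence the character variety $G^r/\!\!/G$ of a free group is birationally acyclic in every characteristic.
\end{enumerate}
\end{exa}

\begin{rem}
The hypothesis on $H^i(G,A)$ cannot be omitted. In characteristic two, the quotient of a supersingular abelian surface by $\pm1$ has an elliptic singularity \cite{Kat}.
\end{rem}

\begin{ques}\label{question}
Is every strongly $F$-regular affine variety birationally acyclic? Is this true at least for pure subrings of smooth $k$-algebras?
\end{ques}

\begin{rem}
For a pure subring of a smooth algebra, Theorem \ref{smooth} still kills a given class on a modification of the smooth cover. What is missing is the descent step. For a finite split extension whose degree is divisible by $p$, the complex $Q$ in the proof of Theorem \ref{main} has rank divisible by $p$, and its trace gives no information.
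\end{rem}

\end{document}
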